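\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ch}{\mathfrak{c}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}
\newenvironment{stmt}[1]{\par\bigskip\noindent\textbf{#1}\ \itshape}{\par\bigskip}
\newenvironment{pf}{\par\noindent\textbf{Proof:}\ }{\hfill$\blacksquare$\par\medskip}

\begin{document}

\title{Finiteness properties of automorphism groups of free metabelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use periodic apartments in Euclidean buildings to show that the automorphism group of the free metabelian group of rank $n\geq 3$ is not of type $FP_{n-2}$. In particular, it is not finitely presented when $n=4$. The same method proves Abramenko's conjecture on groups containing $\SL_2(R)$, together with its analogue for Chevalley groups of every rank.
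\end{abstract}

\section{Introduction}

Let $F_n$ be the free group of rank $n$, and let $M_n=F_n/F_n''$ be the free metabelian group of that rank. We write $\IA(M_n)$ for the kernel of the natural map $\Aut(M_n)\to\GL_n(\Z)$.

In 1982 Bachmuth and Mochizuki proved that $\Aut(M_3)$ is not finitely generated \cite{BM3}. Three years later they showed, as did Roman'kov, that $\Aut(F_n)\to\Aut(M_n)$ is onto for $n\geq4$, so that $\Aut(M_n)$ is then finitely generated \cite{BM4}, \cite{Rom}. Whether $\Aut(M_n)$ is finitely presented for $n\geq 4$ is one of the problems on metabelian groups in the list of Baumslag, Myasnikov, and Shpilrain \cite{BMS}.

Our main result gives a negative answer in rank $4$, and it shows that the failure in rank $3$ has a counterpart in every higher rank:

\begin{stmt}{Theorem A}
For $n\geq3$, the group $\Aut(M_n)$ is not of type $FP_{n-2}$. In particular, $\Aut(M_4)$ is not finitely presented.

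More generally, if $\IA(M_n)\leq\Gamma\leq\Aut(M_n)$, then neither $\Gamma$ nor its image in $\Out(M_n)$ is of type $FP_{n-2}$.
\end{stmt}

Since $\Aut(F_4)$ is finitely presented, it follows that the kernel of $\Aut(F_4)\to\Aut(M_4)$ is not the normal closure of a finite set.

Our second theorem concerns linear groups. We fix some terminology before stating it.

\head{Type $\mathbf{FP_r}$.} A group $\Gamma$ is \emph{of type} $FP_r$ if the trivial module $\Z$ has a free $\Z\Gamma$-resolution $P_*$ with $P_0,\ldots,P_r$ finitely generated. Type $FP_1$ means finitely generated, and finitely presented groups are of type $FP_2$; see Chapter VIII of \cite{Brown}. The \emph{finiteness length} $\phi(\Gamma)$ is the supremum of those $r$ for which $\Gamma$ is of type $FP_r$.

\head{Chevalley groups.} By a \emph{Chevalley group} we mean a split, simply connected, almost simple group scheme $\G$ over $\Z$. For instance, $\SL_{r+1}$ is a Chevalley group of rank $r$. If $J$ is an ideal in a commutative ring $R$, then $\G(R,J)$ is the kernel of $\G(R)\to\G(R/J)$.

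\begin{stmt}{Theorem B}
Let $\G$ be a Chevalley group of rank $r\geq1$. Let $R$ be a finitely generated integral domain of Krull dimension at least $3$, let $J$ be a nonzero ideal of $R$, and let $\Omega$ be any field containing $R$. Then every group $\Gamma$ with $\G(R,J)\leq\Gamma\leq\G(\Omega)$ satisfies
$$\phi(\Gamma)\leq r-1.$$
\end{stmt}

Prompted by a question of Rapinchuk, Abramenko conjectured that for such a ring $R$ no group between $\SL_2(R)$ and $\SL_2(\Frac R)$ is finitely generated. He also asked whether a finitely generated overgroup can be found after enlarging the field. These are Conjecture 5.1 and Question 5.2 of \cite{Abr}. The case $r=1$ of Theorem B proves the conjecture and answers the question in the negative.

\head{Example.} The group $\SL_3(\Z[x^{\pm1},y^{\pm1}])$ is finitely generated, by a theorem of Suslin \cite{Sus}. Theorem B says that it is not finitely presented. If $x$ and $y$ are algebraically independent complex numbers, it is not even contained in a finitely presented subgroup of $\SL_3(\mathbb{C})$.

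\head{Historical remarks.} Bachmuth and Mochizuki proved that $\SL_2(D[x^{\pm1},y^{\pm1}])$ is not finitely generated when $D$ is a domain other than a field \cite{BM2}. Abramenko established his conjecture for polynomial rings $D[x,y]$, where $D$ is a finitely generated domain with infinitely many nonassociate primes \cite{Abr}. For a recent account of the rank one theory, see Ionin--Semidetnov \cite{IS}.

In higher rank, Bux and Wortman bounded the finiteness length of arithmetic groups over function fields \cite{BW}. Bux, K\"ohl, and Witzel proved that bound sharp \cite{BKW}, and Gandini gave another proof of it using finite subgroups \cite{Gan}. Krsti\'c and McCool showed that $\SL_3(D[t])$ is not finitely presented for any domain $D$ \cite{KM}, and Bux, Mohammadi, and Wortman showed that $\SL_n(\Z[t])$ is not of type $FP_{n-1}$ \cite{BMW}. The last result passes to polynomial rings over $\Z$ in several variables by retraction. That argument applies neither to Laurent polynomial rings nor to overgroups.

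\head{Is the bound sharp?} By the results quoted above, Theorem A is sharp for $n=3$ and $n=4$, and Theorem B is sharp in the Example. We prove no lower bounds here. In particular, this paper does not decide the finite presentability of $\Aut(M_n)$ for $n\geq5$.

\begin{stmt}{Question C}
Is $\phi(\Aut(M_n))=n-3$ for every $n\geq3$?
\end{stmt}

\head{Idea behind the proof.} Our starting point is the method of Bux and Wortman \cite{BW}. They use the integral points of a torus to keep a flat subspace of a Euclidean building near an orbit, and they assemble cycles from pieces of that flat. The fillings of these cycles lie in the top dimension of a contractible complex, so they are unique. The fillings are therefore forced through chambers that no single cocompact subcomplex contains.

We keep the torus and the rigidity of top-dimensional chains. Three changes are needed.

First, the argument in \cite{BW} ends with Brown's criterion, which requires finiteness properties of cell stabilizers. We have no control over stabilizers. We use tori that act cocompactly on entire apartments, and we show directly that any chain map from a resolution to the building must cover these apartments.

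Second, $\Aut(M_n)$ acts only semilinearly on the relevant vector space. It moves the valuation, and with it the building. We therefore work with the buildings of all discrete valuations at once.

Third, the chambers that give our contradiction contain the base vertex, so they are not detected by their distance from an orbit. They are detected by a rational function with a point of indeterminacy. For trees, this is the obstruction by nonprincipal ideals that is used in \cite{BM2} and \cite{Abr}.

\head{Outline of the paper.} Section 2 illustrates the argument on a tree. Theorem A is proved in Section 3, and Theorem B in Section 4. The appendix contains a lemma from commutative algebra that is used only for Theorem B.

\section{An example}

The simplest instance of our argument recovers a known theorem \cite{BM2}. Later sections do not depend on this one.

\begin{stmt}{Theorem 2(a) (Bachmuth--Mochizuki)}
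If $R=\Z[x^{\pm1},y^{\pm1}]$, then $\SL_2(R)$ is not finitely generated.
\end{stmt}

Let $X$ be the tree of $\SL_2(\mathbb{Q}(x,y))$ for the $x$-adic valuation. The edges at the base vertex $o$ correspond to the lines in $\mathbb{Q}(y)^2$. Let $\ch_0$ be the edge given by the line of slope $0$.

Suppose $\gamma_1,\ldots,\gamma_k$ generate $\SL_2(R)$. The translates of the segments $[o,\gamma_io]$ form an invariant subtree with finitely many orbits of edges. Like any invariant subtree, it contains the axis of each hyperbolic element of $\SL_2(R)$. As $\SL_2(\mathbb{Q}(x,y))$ is transitive on edges, there is an $f\in\Z[x,y]$, not divisible by $x$, such that all edges of all these axes belong to $\SL_2(R[1/f])\,\ch_0$.

Choose an integer $c$ and a prime $p$ that does not divide $cf(0,c)$. Let $B$ be the localization of $\Z[x,y]$ at $(x,p,y-c)$. Then $R[1/f]\subseteq B[1/x]$. If $h\in\SL_2(B[1/x])$ carries $\ch_0$ to an edge at $o$, then $h$ fixes $o$, so $h\in\SL_2(B)$. One entry of its first column is a unit of $B$. Hence the slope of $h\ch_0$, or its reciprocal, lies in $B/xB$. This fails for $\xi=(y-c)/p$, so the edge of slope $\xi$ lies on no axis.

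Now put $t=p^2/x$, and let
$$a=\begin{pmatrix}t^2+1&t\\ t&1\end{pmatrix},\qquad g=\begin{pmatrix}1&0\\ \xi&1\end{pmatrix}.$$
The matrix $a$, which also appears in Section 3.2 of \cite{BW}, is hyperbolic. Its eigenlines reduce modulo $x$ to the coordinate axes, so its axis contains $\ch_0$. Since $p^2$ divides $a-1$, the conjugate $gag^{-1}$ lies in $\SL_2(R)$. Its axis contains the edge of slope $\xi$, a contradiction.

\section{Proof of Theorem A}

\subsection{Method of proof}

Let $K$ be a field and $V$ a $K$-vector space of dimension $m=r+1\geq2$. A \emph{valuation} will always be a discrete valuation with value group $\Z$. Given a valuation $v$ of $K$, we write $\Oh$ for its ring, $\pi$ for a uniformizer, and $K_v$ and $\widehat\Oh$ for the completions. A bar denotes reduction modulo $\pi$.

Let $X_v$ be the Euclidean building of $V$ at $v$. Its vertices are the homothety classes of $\Oh$-lattices in $V$. Its simplices are given by chains $L_0\supsetneq\cdots\supsetneq L_j\supsetneq\pi L_0$. It is a contractible simplicial complex of dimension $r$, and its $r$-simplices are called \emph{chambers}.

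A \emph{frame} is a set $\Phi$ of $m$ lines that span $V$. It \emph{splits} a lattice that is the sum of its intersections with these lines. The lattices split by $\Phi$ span an \emph{apartment} $\Sigma_v(\Phi)$, a triangulated copy of $\mathbb{R}^m/\mathbb{R}(1,\ldots,1)$. A linear map that is diagonal with respect to $\Phi$ translates this apartment by the vector of valuations of its eigenvalues. Intersections of apartments are convex. For these facts, see Section 6.9 and Chapter 11 of \cite{AB}. If $\F$ is a set of frames of $V$, we put
$$X_v(\F)=\bigcup_{\Phi\in\F}\Sigma_v(\Phi).$$

Completion identifies $X_v$ with the building of $V\otimes K_v$, so the frames of $V\otimes K_v$ also give apartments in $X_v$. We allow these apartments, but the word ``frame'' by itself always means a frame defined over $K$.

Let $\mathrm{P\Gamma L}(V)$ be the group of semilinear bijections of $V$, modulo scalars. It permutes the frames. An element $\gamma$ with field automorphism $\sigma$ induces an isomorphism $X_v\to X_{\gamma v}$, where $\gamma v=v\circ\sigma^{-1}$. This isomorphism takes $\Sigma_v(\Phi)$ to $\Sigma_{\gamma v}(\gamma\Phi)$.

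Suppose a homomorphism $\Gamma\to\mathrm{P\Gamma L}(V)$ is given. An apartment $\Sigma\subseteq X_v$, possibly defined only over $K_v$, is \emph{$\Gamma$-periodic} if some subgroup $H\cong\Z^r$ of $\Gamma$ has its image in $\mathrm{PGL}(V)$, preserves $\Sigma$, and acts on $\Sigma$ faithfully as a lattice of translations.

\begin{stmt}{Proposition A*}
Let $\Gamma\to\mathrm{P\Gamma L}(V)$ be a homomorphism, where $\Gamma$ is of type $FP_r$. There is a finite set $\F$ of frames such that, for every valuation $v$ of $K$, every $\Gamma$-periodic apartment of $X_v$ is contained in $X_v(\Gamma\F)$.
\end{stmt}

We prove this in Sections 3.2 and 3.3. Section 3.4 produces periodic apartments through prescribed chambers, and Section 3.5 gives a way to recognize chambers outside $X_v(\Gamma\F)$. In Sections 3.6 and 3.7 we apply these results to $\Aut(M_n)$.

\subsection{Chambers that a resolution cannot avoid}

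We write $C_*(X)$ for the oriented simplicial chain complex of $X$ over $\Z$. The next lemma plays the part of the uniqueness of fillings in \cite{BW}.

\begin{stmt}{Lemma 3.2(a)}
Let $H\cong\Z^r$ act on a contractible $r$-dimensional simplicial complex $X$. Let $\Sigma\subseteq X$ be an invariant subcomplex that is a triangulated Euclidean $r$-space, on which $H$ acts faithfully as a lattice of translations. Let $P_*$ be a resolution of $\Z$ by $\Z H$-modules, and let $\theta:P_*\to C_*(X)$ be an $H$-equivariant chain map that preserves augmentations. Then each chamber of $\Sigma$ is in the support of an element of $\theta(P_r)$.
\end{stmt}

\begin{pf}
The complex $C_*(\Sigma)$ is a free $\Z H$-resolution of $\Z$. By the comparison theorem (I.7.4 of \cite{Brown}), there is an equivariant chain map $\eta:C_*(\Sigma)\to P_*$ that preserves augmentations. By the same theorem, $\theta\eta$ is homotopic to the inclusion $C_*(\Sigma)\to C_*(X)$ through an equivariant chain homotopy $s$. Since $C_{r+1}(X)=0$, we have
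$$\theta\eta(z)-z=s(\partial z)\qquad\text{for all }z\in C_r(\Sigma).$$

Orient $\Sigma$. Let $z$ be a sum of positively oriented chambers, one from each $H$-orbit in $\Sigma$. It projects to the fundamental cycle of the torus $H\backslash\Sigma$. Thus $\partial z$ vanishes in the coinvariants of $C_{r-1}(\Sigma)$, that is, $\partial z$ is a sum of chains $(h-1)y$ with $h\in H$. The same is then true of $s(\partial z)$.

Given a chamber $\ch$ of $\Sigma$, define $\lambda:C_r(X)\to\Z$ to be $1$ on the positively oriented chambers in $H\ch$ and $0$ on all chambers outside $H\ch$. Translations preserve orientation, so $\lambda$ is $H$-invariant. Hence $\lambda(s(\partial z))=0$, and
$$\lambda(\theta\eta(z))=\lambda(z)=1.$$
Some $h\ch$ is therefore in the support of $\theta\eta(z)$, and $\ch$ is in the support of $\theta(h^{-1}\eta(z))$.
\end{pf}

\subsection{All valuations at once}

We need to fill cycles using a finite set of frames that does not depend on the valuation.

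\begin{stmt}{Lemma 3.3(a)}
For each finite set $\F$ of frames there is a finite set $\F'$ of frames such that, for every valuation $v$, the complex $X_v(\F')$ is acyclic and contains $X_v(\F)$.
\end{stmt}

\begin{pf}
Fix a basis $b_1,\ldots,b_m$ of $V$, and let $V_j$ be the span of $b_1,\ldots,b_j$. Call a frame \emph{triangular} if it is spanned by vectors $b_j'\in b_j+V_{j-1}$, where $1\leq j\leq m$.

Let $\Phi\in\F$, and take coordinates with respect to a basis $e_1,\ldots,e_m$ that spans its lines. Call an ordering $(i_1,\ldots,i_m)$ of the indices \emph{admissible} if, for each $j$, the coordinates $i_1,\ldots,i_j$ map $V_j$ isomorphically onto $K^j$. An admissible ordering determines a triangular frame: let $b_j'$ be the unique vector in $b_j+V_{j-1}$ whose coordinates $i_1,\ldots,i_{j-1}$ vanish. Let $\F'$ consist of the frames obtained in this way from all $\Phi\in\F$, together with the frame of $b_1,\ldots,b_m$. This is a finite set, defined without reference to a valuation.

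Now fix $v$ and a chamber $\ch$ of $\Sigma_v(\Phi)$. There are real numbers $\omega_1,\ldots,\omega_m$, pairwise incongruent modulo $\Z$, such that the lattices representing vertices of $\ch$ are the sets $\{\nu\geq\rho\}$ for $\rho\in\mathbb{R}$, where
$$\nu\Big(\sum_i a_ie_i\Big)=\min_i\,\big(v(a_i)+\omega_i\big).$$
(After reordering and rescaling the $e_i$, one can take $\omega_i=i/m$.)

We construct an admissible ordering by Gaussian elimination. Suppose $i_1,\ldots,i_{j-1}$ have been chosen and these coordinates map $V_{j-1}$ isomorphically onto $K^{j-1}$. Then $b_j'$ is defined and nonzero. Let $i_j$ be the index at which the minimum defining $\nu(b_j')$ is attained. That coordinate of $b_j'$ is nonzero. So $i_j$ is a new index, and the coordinates $i_1,\ldots,i_j$ map $V_j$ isomorphically onto $K^j$.

The numbers $\nu(b_j')\in\omega_{i_j}+\Z$ are pairwise incongruent modulo $\Z$. By the ultrametric inequality,
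$$\nu\Big(\sum_j a_jb_j'\Big)=\min_j\,\big(v(a_j)+\nu(b_j')\big).$$
Hence the frame of the $b_j'$ splits every lattice of $\ch$. This proves $X_v(\F)\subseteq X_v(\F')$.

Finally, the frames in $\F'$ are the images of the frame of $b_1,\ldots,b_m$ under finitely many upper unitriangular matrices. All these matrices preserve the lattice $\bigoplus_j\Oh\pi^{jN}b_j$ when $N$ is large. So the apartments that make up $X_v(\F')$ share a vertex. Every intersection of some of them is nonempty and convex, and the Mayer--Vietoris sequence shows by induction that their union is acyclic.
\end{pf}

\head{Proof of Proposition A*.} Let $v$ range over all valuations of $K$. For $j\geq0$, define
$$D_j\subseteq\prod_v C_j(X_v)$$
to be the group of families $(c_v)$ for which there is a single finite set $\F$ of frames such that every $c_v$ is supported in $X_v(\F)$. Put $D_{-1}=\prod_v\Z$. The boundary maps and augmentations give a complex
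$$0\to D_r\to\cdots\to D_0\to D_{-1}\to0,$$
which is exact by Lemma 3.3(a). The group $\Gamma$ acts on it by $(\gamma c)_{\gamma v}=\gamma(c_v)$, and it fixes the constant family $1\in D_{-1}$.

Choose a free $\Z\Gamma$-resolution $P_*$ of $\Z$ with $P_r$ finitely generated. The diagonal map $\Z\to D_{-1}$ lifts to a $\Gamma$-equivariant chain map $\theta:P_*\to D_*$. Let $\theta_v:P_*\to C_*(X_v)$ be its component at $v$.

Choose one finite set $\F$ of frames that serves for the images of all members of a finite basis of $P_r$. For such a basis element $e$ and any $\gamma\in\Gamma$, the chain
$$\theta_v(\gamma e)=\gamma\big(\theta_{\gamma^{-1}v}(e)\big)$$
is supported in $X_v(\gamma\F)$. So every element of $\theta_v(P_r)$ is supported in $X_v(\Gamma\F)$.

Let $\Sigma\subseteq X_v$ be $\Gamma$-periodic, with translation group $H$. Since $H$ acts linearly, it fixes $v$, and $\theta_v$ is $H$-equivariant. Lemma 3.2(a) gives $\Sigma\subseteq X_v(\Gamma\F)$.\hfill$\blacksquare$

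\subsection{A supply of periodic apartments}

In this section and the next, $V=K^m$ with standard basis $e_1,\ldots,e_m$, and $v$ is fixed. Let $\Sigma_0$ be the apartment of the standard frame. Let $\ch_0\subseteq\Sigma_0$ be the chamber given by the lattices
$$L_j=\Oh e_1+\cdots+\Oh e_j+\pi\Oh^m,\qquad 1\leq j\leq m.$$

The tori in \cite{BW} get their integral points from Dirichlet's unit theorem, which is not available over our rings. We use explicit units that come from a polynomial of the form $\prod_i(\lambda-a_i)-1$. This device is classical in number theory, and it was used for $\SL_n(\Z[t])$ in \cite{BMW}. We need a version that also controls a congruence condition and the position of the apartment. Below, $\Z[t]$ denotes the subring of $K$ generated by $t$.

\begin{stmt}{Lemma 3.4(a)}
Let $t\in K$ with $v(t)<0$. There are a subgroup $H\cong\Z^{m-1}$ of $\SL_m(\Z[t],t\Z[t])$ and a matrix $k\in\SL_m(\widehat\Oh)$ such that:
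\begin{itemize}
\item[(i)] $k\equiv1\pmod\pi$; and
\item[(ii)] $k^{-1}Hk$ is diagonal, and the valuations of the diagonal entries embed it as a lattice in the hyperplane of $\mathbb{R}^m$ on which the coordinates sum to $0$.
\end{itemize}
\end{stmt}

\begin{pf}
Let $E$ be the cyclic permutation matrix with $Ee_i=e_{i+1}$. Subscripts are read cyclically in $\{1,\ldots,m\}$. Put
$$T=\mathrm{diag}(t,t^2,\ldots,t^m)+E.$$
Its characteristic polynomial is $\chi(\lambda)=\prod_{j=1}^m(\lambda-t^j)-1$. Thus $\det(T-t^j)=(-1)^{m+1}$. Also $T-t^j\equiv E\pmod t$. It follows that the commuting matrices
$$h_j=(T-t^j)^m,\qquad 1\leq j\leq m-1,$$
lie in $\SL_m(\Z[t],t\Z[t])$. Let $H$ be the group they generate.

For $i\neq j$ we have $v(t^i-t^j)=\max(i,j)\,v(t)<0$. Hence the polynomial
$$\frac{\chi(t^i+Y)}{\prod_{j\neq i}(t^i-t^j)}=Y\prod_{j\neq i}\Big(1+\frac{Y}{t^i-t^j}\Big)-\prod_{j\neq i}\frac1{t^i-t^j}$$
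lies in $\Oh[Y]$ and is congruent to $Y$ modulo $\pi$. By Hensel's lemma, $\chi$ has a root $\lambda_i\in t^i+\pi\widehat\Oh$.

The equation $Tw=\lambda_iw$ says that $w_j=w_{j-1}/(\lambda_i-t^j)$ for all $j$. Since $\chi(\lambda_i)=0$, this cyclic recursion has a solution with $w_i=1$. Its other coordinates lie in $\pi\widehat\Oh$. The matrix with these $m$ eigenvectors as columns is congruent to $1$ modulo $\pi$. Dividing one column by the determinant gives a matrix $k\in\SL_m(\widehat\Oh)$ that satisfies (i) and diagonalizes $H$.

Put $n_{ij}=v(\lambda_i-t^j)$. For $i\neq j$ this equals $\max(i,j)\,v(t)$, so the matrix $(n_{ij})$ is symmetric with negative entries off the diagonal. Its rows sum to $0$ because $\prod_j(\lambda_i-t^j)=1$. Consequently
$$\sum_{i,j}n_{ij}z_iz_j=\sum_{i<j}|n_{ij}|\,(z_i-z_j)^2\qquad\text{for }z\in\mathbb{R}^m,$$
and the kernel of $(n_{ij})$ consists of the constant vectors. So its first $m-1$ columns are linearly independent, and each has coordinate sum $0$. The valuation vector of $k^{-1}h_jk$ is $m$ times the $j$-th column. This proves (ii), and it shows that $H\cong\Z^{m-1}$.
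\end{pf}

\begin{stmt}{Lemma 3.4(b)}
Let $R\subseteq K$ be a subring on which $v$ takes a negative value, and let $J$ be a nonzero ideal of $R$. For every $g\in\SL_m(\Frac R)$, the chamber $g\ch_0$ lies in an $\SL_m(R,J)$-periodic apartment.
\end{stmt}

\begin{pf}
Choose a nonzero $d\in R$ such that $dg$ and $dg^{-1}$ have entries in $R$. Multiplying a nonzero element of $d^2J$ by a high power of an element of $R$ of negative valuation, we find $t\in d^2J$ with $v(t)<0$. Take $H$ and $k$ from Lemma 3.4(a). Then
$$gHg^{-1}\subseteq 1+t\,g\Mat_m(R)g^{-1}\subseteq1+\Mat_m(J),$$
so $gHg^{-1}\leq\SL_m(R,J)$. By (ii), this group acts on $gk\Sigma_0$ as a lattice of translations. By (i), $k$ fixes $\ch_0$, so $gk\Sigma_0$ contains $g\ch_0$.
\end{pf}

\subsection{A chamber out of reach}

An \emph{obstruction} for $v$ is a pair $(B,\xi)$ where
\begin{itemize}
\item $B\subseteq\Oh$ is a local ring that contains a uniformizer $\pi$ and satisfies $B\cap\pi\Oh=\pi B$; and
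\item $\xi$ is a unit of $\Oh$ such that neither $\bar\xi$ nor $\bar\xi^{-1}$ lies in the subring $\bar B=B/\pi B$ of the residue field.
\end{itemize}
Applying the first condition repeatedly gives
\begin{equation}\label{cap}
B[1/\pi]\cap\Oh=B.
\end{equation}

\begin{stmt}{Lemma 3.5(a)}
Let $(B,\xi)$ be an obstruction. No column of an invertible matrix over $\bar B$ is proportional to $(1,\bar\xi,0,\ldots,0)$.
\end{stmt}

\begin{pf}
As $\bar B$ is local, some entry of the column is a unit of $\bar B$. If it is the first entry, then $\bar\xi\in\bar B$. If it is the second, then $\bar\xi^{-1}\in\bar B$.
\end{pf}

Let $g_\xi$ be the elementary matrix that sends $e_1$ to $e_1+\xi e_2$ and fixes the other $e_i$.

\begin{stmt}{Lemma 3.5(b)}
Let $(B,\xi)$ be an obstruction, and put $S=B[1/\pi]$. If a frame $\Phi$ is spanned by an $S$-basis of $S^m$, then $g_\xi\ch_0$ is not contained in $\Sigma_v(\Phi)$.
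\end{stmt}

\begin{pf}
Suppose it is, and let $w_1,\ldots,w_m$ be the basis. Then $\Phi$ splits $g_\xi L_m=\Oh^m$. After multiplying the $w_i$ by powers of $\pi$, which are units of $S$, we may assume that they are also an $\Oh$-basis of $\Oh^m$. By (\ref{cap}), they are the columns of a matrix in $\GL_m(B)$.

The frame $\Phi$ splits $g_\xi L_1$ as well. So the line $g_\xi L_1/\pi\Oh^m$ is spanned by one of the $\bar w_i$. This line is also spanned by $(1,\bar\xi,0,\ldots,0)$, contrary to Lemma 3.5(a).
\end{pf}

\subsection{The semilinear action of $\Aut(M_n)$}

Fix $n\geq3$. Let $Q=M_n/M_n'$ be the free abelian group on $x_1,\ldots,x_n$. For the rest of Section 3,
$$R=\Z Q=\Z[x_1^{\pm1},\ldots,x_n^{\pm1}],\qquad K=\Frac R,\qquad m=n-1,\qquad r=n-2.$$

Let $\varepsilon_1,\ldots,\varepsilon_n$ be the standard basis of $K^n$, and define a linear form $\delta$ on $K^n$ by $\delta(\varepsilon_i)=x_i-1$. The Magnus embedding (\cite{Mag}; see also \cite{Bac} and \cite{RS}) identifies $M_n$ with the group
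$$\{\,(a,w)\in Q\times R^n\mid\delta(w)=a-1\,\},\qquad(a,w)(a',w')=(aa',\,w+aw').$$
The commutator subgroup $M_n'$ becomes the $R$-module $N=R^n\cap\ker\delta$. Conjugation by $(a,w)$ acts on $N$ as multiplication by $a$.

Let $V=\ker\delta=N\otimes_RK$, which has dimension $m$. An automorphism $\gamma$ of $M_n$ induces an automorphism $\sigma\in\GL_n(\Z)$ of $Q$, and hence of $R$ and of $K$. The restriction of $\gamma$ to $N$ is $\sigma$-semilinear, so it extends to a $\sigma$-semilinear bijection of $V$. Inner automorphisms act by scalars. We obtain homomorphisms
$$\Aut(M_n)\to\Out(M_n)\to\mathrm{P\Gamma L}(V).$$

Put $y=x_n-1$, and let
$$e_i=y\,\varepsilon_i-(x_i-1)\,\varepsilon_n\in N,\qquad1\leq i\leq m.$$
If $w=\sum_iw_i\varepsilon_i\in N$, then $yw=\sum_{i\leq m}w_ie_i$. Thus
\begin{equation}\label{basis}
yN\subseteq Re_1\oplus\cdots\oplus Re_m\subseteq N.
\end{equation}
We use the basis $e_1,\ldots,e_m$ to identify $V$ with $K^m$. The following is a standard consequence of Bachmuth's description of $\IA(M_n)$ \cite{Bac}.

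\begin{stmt}{Lemma 3.6(a)}
The group $\IA(M_n)$ contains a copy of $\SL_m(R,yR)$ that acts on $V=K^m$ in the standard way.
\end{stmt}

\begin{pf}
Extend $h\in\SL_m(R,yR)$ to $K^n=V\oplus K\varepsilon_n$ by letting it fix $\varepsilon_n$. Then $\delta h=\delta$. For $i\leq m$,
$$h\varepsilon_i=\varepsilon_i+y^{-1}(h-1)e_i\in R^n.$$
The same holds for $h^{-1}$, so $hR^n=R^n$. Therefore $(a,w)\mapsto(a,hw)$ is an automorphism of $M_n$. It acts trivially on $Q$, and it acts on $V$ as $h$.
\end{pf}

\subsection{One obstruction for all automorphisms}

The frames in an $\Aut(M_n)$-orbit may involve infinitely many different denominators. The next lemma inverts all of them at once. Let $v$ be the $x_1$-adic valuation of $K$, with $\pi=x_1$.

\begin{stmt}{Lemma 3.7(a)}
For each nonzero $f\in R$ there is an obstruction $(B,\xi)$ for $v$ such that $R\subseteq B[1/\pi]$, and such that $\sigma(f)$ is a unit of $B[1/\pi]$ for every $\sigma\in\GL_n(\Z)$.
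\end{stmt}

\begin{pf}
The Newton polytope of $f$ is the convex hull in $\mathbb{R}^n$ of the exponents of its monomials. Let $\ell$ be the number of points of $\Z^n$ in this polytope. Neither $\ell$ nor the set of nonzero coefficients changes when $f$ is replaced by $\sigma(f)$.

Choose a prime $p$ that divides no nonzero coefficient of $f$. Choose a monic $q\in\Z[x_2]$ of degree $\ell+1$ that is irreducible modulo $p$. Its degree is at least $2$, so its constant term is nonzero modulo $p$. Put $R'=\Z[x_2^{\pm1},\ldots,x_n^{\pm1}]$. Then $(p,q)$ is a prime ideal of $R'$. Define
$$B=R'[x_1]_{(x_1,\,p,\,q)},\qquad\xi=q/p.$$

The element $x_1$ is prime in $B$, and $\Oh$ is the localization of $B$ at $x_1B$. So $B\cap\pi\Oh=\pi B$. The ring $\bar B=R'_{(p,q)}$ is a unique factorization domain in which $p$ and $q$ are nonassociate primes. Hence $(B,\xi)$ is an obstruction. Clearly $R\subseteq B[1/\pi]$.

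Given $\sigma$, write $\sigma(f)=x_1^j(f_0+x_1f_1)$ with $0\neq f_0\in R'$ and $f_1\in R'[x_1]$. It suffices to show that $f_0\notin(p,q)$, since then $f_0+x_1f_1$ is a unit of $B$.

Suppose $f_0\in(p,q)$. Reduce $f_0$ modulo $p$, and view the result as a Laurent polynomial in $x_3,\ldots,x_n$ over $\mathbb{F}_p[x_2^{\pm1}]$. All its coefficients are multiples of $q$. By the choice of $p$, one of them is nonzero. The largest and smallest exponents in a nonzero multiple of $q$ differ by at least $\ell+1$. So the Newton polytope of $\sigma(f)$ contains a segment, parallel to the second axis, with more than $\ell$ lattice points. This contradicts the definition of $\ell$.
\end{pf}

\head{Conclusion of the proof.} Let $\Gamma$ be a subgroup of $\Aut(M_n)$ that contains $\IA(M_n)$, or the image of such a subgroup in $\Out(M_n)$. Suppose that $\Gamma$ is of type $FP_r$, and let $\F$ be given by Proposition A*.

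For each frame in $\F$, choose vectors $w_1,\ldots,w_m\in N$ that span its lines. The $R$-module $N$ is finitely generated and $\F$ is finite. So there is a nonzero $f\in yR$ such that
$$fN\subseteq Rw_1+\cdots+Rw_m$$
for each of these choices. Applying $\gamma\in\Aut(M_n)$, with induced $\sigma\in\GL_n(\Z)$, gives
\begin{equation}\label{moved}
\sigma(f)N\subseteq R\,\gamma w_1+\cdots+R\,\gamma w_m\subseteq N.
\end{equation}

Take $(B,\xi)$ from Lemma 3.7(a), and put $S=B[1/\pi]$. Since $y$ divides $f$, it is a unit of $S$. By (\ref{basis}), the $S$-span of $N$ is $S^m$. By (\ref{moved}), every frame in $\Gamma\F$ is then spanned by an $S$-basis of $S^m$. Lemma 3.5(b) yields
$$g_\xi\ch_0\nsubseteq X_v(\Gamma\F).$$

On the other hand, $x_1^{-1}\in R$ has negative valuation. By Lemmas 3.4(b) and 3.6(a), the chamber $g_\xi\ch_0$ lies in an $\IA(M_n)$-periodic apartment. The translation group acts faithfully on this apartment, so it injects into $\Out(M_n)$. The apartment is therefore $\Gamma$-periodic in either case, and Proposition A* places it inside $X_v(\Gamma\F)$.

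This contradiction proves Theorem A.

\section{Proof of Theorem B}

Suppose that $\G(R,J)\leq\Gamma\leq\G(\Omega)$ and that $\Gamma$ is of type $FP_r$. As $r\geq1$, the group $\Gamma$ is finitely generated. Hence $\Gamma\leq\G(K)$ for some finitely generated field $K$ with $R\subseteq K\subseteq\Omega$.

By Lemma 5(a) in the appendix, $K$ has a valuation $v$ that takes a negative value on $R$ and has the following property: each finitely generated subring of $K$ lies in $B[1/\pi]$ for some obstruction $(B,\xi)$ with $\xi\in\Frac R$. Since $\Gamma$ is linear, this one valuation will be enough.

\subsection{Periodic apartments in the other types}

Fix a split maximal torus $\mathbf{T}$ of $\G$ and a Borel subgroup $\mathbf{P}$ containing it, both over $\Z$. Let $X$ be the building of $\G(K_v)$. We use the following facts from \cite{BT}.

The building $X$ is a contractible $r$-dimensional simplicial complex. The group $\mathbf{T}(K_v)$ acts on the standard apartment $\Sigma_0$ by translations, through the valuation map to the cocharacter lattice. There is a chamber $\ch_0\subseteq\Sigma_0$ whose stabilizer is the Iwahori subgroup
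$$I=\{\,h\in\G(\widehat\Oh)\mid\bar h\in\mathbf{P}(\Oh/\pi\Oh)\,\}.$$
The group $\G(K_v)$ is transitive on chambers. So is $\G(K)$, because it is dense in $\G(K_v)$ and $I$ is open.

\begin{stmt}{Lemma 4.1(a)}
For every $g\in\G(\Frac R)$, the chamber $g\ch_0$ lies in an apartment on which a subgroup $\Z^r\leq\G(R,J)$ acts faithfully as a lattice of translations.
\end{stmt}

\begin{pf}
Every reduced irreducible root system has a closed subsystem of full rank whose components are all of type $A$. For $D_r$, take a product of copies of $D_2=A_1\times A_1$ and at most one copy of $D_3=A_3$. The remaining types are covered by the standard inclusions
$$D_r\subseteq B_r,\qquad A_1^r\subseteq C_r,\qquad D_4\subseteq F_4,\qquad A_2\subseteq G_2,$$
$$A_2^3\subseteq E_6,\qquad A_7\subseteq E_7,\qquad A_8\subseteq E_8.$$
The simply connected cover of the corresponding subgroup gives a homomorphism of group schemes over $\Z$,
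$$\iota:\SL_{m_1}\times\cdots\times\SL_{m_s}\to\G.$$
It embeds the cocharacter lattice of the diagonal torus with finite index in that of $\mathbf{T}$.

Fix a closed embedding of $\G$ in some $\SL_N$ over $\Z$. Choose a nonzero $d\in R$ that clears the denominators of $g$ and $g^{-1}$, and choose $t\in d^2J$ with $v(t)<0$. Apply Lemma 3.4(a) to each factor to get groups $H_i$ and matrices $k_i$. Put
$$H=\iota(H_1\times\cdots\times H_s),\qquad k=\iota(k_1,\ldots,k_s).$$
Then $k\equiv1\pmod\pi$, so $k$ fixes $\ch_0$. The product of the $H_i$ acts faithfully on $k\Sigma_0$ as a lattice of translations, so $H\cong\Z^r$. Finally, $H\leq\G(R,tR)$, and hence $gHg^{-1}\leq\G(R,J)$ as in Lemma 3.4(b). The apartment $gk\Sigma_0$ is the one we want.
\end{pf}

\subsection{The contradiction}

Choose a free $\Z\Gamma$-resolution $P_*$ of $\Z$ with $P_r$ finitely generated. Since $X$ is contractible, there is an equivariant chain map $\theta:P_*\to C_*(X)$ that preserves augmentations. The supports of the elements of $\theta(P_r)$ lie in finitely many orbits $\Gamma g_1\ch_0,\ldots,\Gamma g_j\ch_0$, with $g_i\in\G(K)$. Choose a finitely generated subring $A\subseteq K$ such that $\G(A)$ contains $\Gamma$ and all the $g_i$. Lemmas 3.2(a) and 4.1(a) give
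\begin{equation}\label{cover}
\G(\Frac R)\subseteq\G(A)\,I.
\end{equation}

Now choose an obstruction $(B,\xi)$ with $A\subseteq B[1/\pi]$ and $\xi\in\Frac R$. Let $\alpha$ be a simple root, and let $g=x_{-\alpha}(\xi)$ be the corresponding negative root element. By (\ref{cover}), there is an $h\in\G(A)\cap gI$. As $g\in\G(\Oh)$, we have $h\in\G(\widehat\Oh)$. Then (\ref{cap}) shows that $h\in\G(B)$.

Let $\G$ act on the Weyl module over $\Z$ whose highest weight is the fundamental weight belonging to $\alpha$. This module has a basis whose first member $e_1$ is a highest weight vector and whose second member $e_2$ satisfies
$$x_{-\alpha}(\xi)e_1=e_1+\xi e_2.$$
The group $\mathbf{P}$ preserves the line through $e_1$. So $\bar he_1$ is proportional to $\bar ge_1=e_1+\bar\xi e_2$. But $\bar he_1$ is a column of an invertible matrix over $\bar B$. This contradicts Lemma 3.5(a), and Theorem B is proved.

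\section{Appendix}

It remains to construct the valuation used in Section 4. We need two standard results; see \cite{Mats} and \cite{Eis}.

The first is finiteness of normalization: the integral closure of a finitely generated domain in a finite extension of its fraction field is a finite module over that domain. The second is generic freeness: if $E$ is a finitely generated algebra over a noetherian domain $R_0$, then $E[1/d]$ is a free $R_0[1/d]$-module for some nonzero $d\in R_0$.

\begin{stmt}{Lemma 5(a)}
Let $R$ be a finitely generated domain of Krull dimension at least $3$, contained in a finitely generated field $K$. There is a valuation $v$ of $K$ such that:
\begin{itemize}
\item[(i)] $v$ takes a negative value on $R$; and
\item[(ii)] for each finitely generated subring $A\subseteq K$, there is an obstruction $(B,\xi)$ for $v$ with $A\subseteq B[1/\pi]$ and $\xi\in\Frac R$.
\end{itemize}
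\end{stmt}

\begin{pf}
The transcendence degree of $\Frac R$ over its prime field is at least $2$ in characteristic $0$, and at least $3$ in characteristic $p$. So $R$ contains a polynomial ring $D[x,y]$, where $D=\Z$ or $D=\mathbb{F}_p[z]$. Put $R_0=D[y]$ and $s=1/x$. Adjoin further algebraically independent elements of $K$ to $R_0$ to obtain a ring $R_1$, such that $R_1[s]$ is a polynomial ring over $R_1$ and $K$ is finite over its fraction field.

Let $C$ be the integral closure of $R_1[s]$ in $K$. It is a finitely generated normal domain with fraction field $K$. Choose a prime $\mathfrak{p}$ of $C$ lying over $(s)$. It has height one, so $\Oh=C_{\mathfrak{p}}$ is a discrete valuation ring. Let $v$ be its valuation, and let $\pi\in C$ be a uniformizer. Since $v(x)=-v(s)<0$, part (i) holds.

Let $A$ be given. Each nonzero element of $K$ is a power of $\pi$ times a unit of $C_{\mathfrak{p}}$. Both the ring $A$ and the ideal $\mathfrak{p}$ are finitely generated. So there is an $f\in C\setminus\mathfrak{p}$ such that $C'=C[1/f]$ satisfies
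$$\mathfrak{p}C'=\pi C'\qquad\text{and}\qquad A\subseteq C'[1/\pi].$$
The ring $E=C'/\pi C'$ is a finitely generated domain that contains $R_0$. Choose a nonzero $d\in R_0=D[y]$ such that $E[1/d]$ is free over $R_0[1/d]$. It is nonzero, and hence faithfully flat.

The ring $D$ is infinite and has infinitely many nonassociate primes. Choose $c\in D$ with $d(c)\neq0$, and a prime $a\in D$ that does not divide $d(c)$. Put $b=y-c$. Then $a,b$ is a regular sequence in $R_0$, and it generates a maximal ideal that does not contain $d$. By faithful flatness, some prime of $E$ lies over this maximal ideal. Let $\mathfrak{q}$ be its preimage in $C'$, and define
$$B=C'_{\mathfrak{q}},\qquad\xi=b/a\in\Frac R.$$

Certainly $A\subseteq B[1/\pi]$. The ideal $\pi B$ is prime and $\Oh$ is the localization of $B$ at it, so $B\cap\pi\Oh=\pi B$. Neither $a$ nor $b$ lies in $\mathfrak{p}$, so $\xi$ is a unit of $\Oh$.

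By flatness, $a,b$ is a regular sequence in the maximal ideal of the local domain $\bar B$. Thus $b$ is not a zero divisor on the nonzero ring $\bar B/a\bar B$, and in particular $b/a\notin\bar B$. If $a=ub$ with $u\in\bar B$, then regularity gives $u=u'a$ for some $u'\in\bar B$. Then $u'b=1$, which is impossible. So $a/b\notin\bar B$ either, and $(B,\xi)$ is an obstruction.
\end{pf}

\end{document}
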